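\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\defterm}[1]{\textbf{\emph{#1}}}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}
\def\bA{\mathbb{A}}\def\Gm{\mathbb{G}_{\mathrm m}}
\def\cB{\mathscr{B}}\def\cE{\mathscr{E}}\def\cF{\mathscr{F}}\def\cG{\mathscr{G}}
\def\cK{\mathscr{K}}\def\cL{\mathscr{L}}\def\cO{\mathscr{O}}\def\cP{\mathscr{P}}
\def\cS{\mathscr{S}}\def\cT{\mathscr{T}}
\def\g{\mathfrak{g}}\def\fb{\mathfrak{b}}\def\fn{\mathfrak{n}}\def\ft{\mathfrak{t}}\def\fc{\mathfrak{c}}
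\def\T{\mathrm{T}}\def\rH{\mathrm{H}}\def\RG{\mathrm{R}\Gamma}
\def\Dbc{\mathbf{D}^{\mathrm b}_{\mathrm c}}
\def\Bun{\mathrm{Bun}}\def\Pic{\mathrm{Pic}}\def\Per{\mathrm{Per}}\def\Wh{\mathrm{Wh}}
\def\CT{\mathrm{CT}}\def\Hyp{\mathrm{Hyp}}\def\Sym{\mathrm{Sym}}\def\sst{\mathrm{ss}}
\def\ord{\operatorname{ord}}

\begin{document}

\title{Rankin--Selberg unfolding via perverse pullbacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the period functors of Khan, Kinjo, Park and Safronov for the smooth affine Hamiltonian varieties whose semistable locus is the Whittaker space. No polarization is assumed. Away from poles, the period of a Hecke eigensheaf is the $L$-function of a multiplicity-free representation of the dual group, which we read off from a toric subvariety. This gives the value predicted by Ben-Zvi, Sakellaridis and Venkatesh for the smooth duals of all representations on which the centre acts through a group containing the scalars. The first step is an unfolding theorem for arbitrary smooth affine Hamiltonian varieties: the period can be computed on the space of quasimaps, for any stability character.
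\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Periods of Hamiltonian spaces}

Let $G$ be a connected reductive group and $\Sigma$ a smooth projective curve with a spin structure. Let $M$ be a smooth Hamiltonian $G$-variety with a grading, that is, a commuting $\Gm$-action for which the symplectic form $\omega$ and the moment map $\mu$ have weight $2$. Khan, Kinjo, Park and Safronov \cite{KKPS2} consider the stack $\pi\colon X=\Bun_G^M\to\Bun_G$ of twisted maps from $\Sigma$ to $[M/G]$. Given an orientation, the perverse pullback $\pi^\varphi$ of \cite{KKPS1} defines the \emph{period}
\[\Per_M(\cF)=\RG_c(X,\pi^\varphi\cF)\]
of a sheaf $\cF$ on $\Bun_G$. In their notation this is $\mathrm{ind}^{G\to\mathrm{pt}}_M(\cF)$.

The construction answers a need of the global duality conjecture of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}. That conjecture predicts that for hyperspherical $M$ the period of a Hecke eigensheaf is an $L$-function determined by the dual space $\check M$. In \cite{KKPS2} the functor $\Per_M$ is matched with classical constructions for cotangent bundles and for the Whittaker space $G\times\cS$, where $\cS$ is the Kostant slice. Our aim is to evaluate it directly from the symplectic geometry of $M$.

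\subsection*{Unfolding}

Classically one evaluates a period by unfolding it: one performs a series of Fourier expansions, and discards at each step the terms which vanish by cuspidality. These expansions depend on a polarization and are found case by case. Sakellaridis and Venkatesh \cite[\S9.5]{SV} interpret them as Fourier transforms between different spherical varieties. Our first result replaces them by geometric invariant theory.

Let $M$ be affine and let $\theta$ be a character of $G$, with semistable locus $M^\sst$. The \emph{quasimaps} form the open substack $X_{M^\sst}\subset X$ of maps which generically land in $M^\sst$, as in \cite{CKM}.

\begin{maintheorem}[Theorem \ref{thm:unfolding}]\label{main:unfolding}
Let $M$ be any smooth affine graded Hamiltonian $G$-variety, with an orientation of $X$, and let $\cF\in\Dbc(\Bun_G)$ be $\theta$-regular. Then the natural map
\[\RG_c(X_{M^\sst},\pi^\varphi\cF)\longrightarrow\Per_M(\cF)\]
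is an isomorphism.
\end{maintheorem}

Regularity (Definition \ref{def:regular}) is a condition on finitely many constant terms. It plays the role of staying away from the poles of an $L$-function. It holds in the following cases.
\begin{itemize}
\item $\cF$ is cuspidal and the connected centre of $G$ acts on $M$ with finite stabilizers.
\item $\cF$ is a cuspidal eigensheaf, and finitely many rank one local systems attached to its eigenvalue have order greater than $2$.
\item $\cF$ is a very general twist of an arbitrary constructible complex with nilpotent singular support.
\end{itemize}

The proof stratifies $X$ by the Kempf--Ness type of the generic value of a map. The idea of decomposing a microlocal problem along Kempf--Ness strata is due to McGerty and Nevins \cite{MN}, and our strata are modelled on those of \cite{HL}. We treat each stratum by hyperbolic localization \cite{Bra,DG}, whose compatibility with vanishing cycles has been used in \cite{Ric,Des,KPS}.

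\subsection*{Rankin--Selberg spaces}

We call $M$ a \emph{Rankin--Selberg space} if it has a homogeneous semi-invariant function $\theta$ such that
\[\{m\in M\mid\theta(m)\ne0,\ \mu(m)\text{ is nilpotent}\}\]
is a single free $G$-orbit. This holds whenever $\{\theta\neq0\}$ is the Whittaker space. Write $\Wh$ for the Whittaker functional.

\begin{maintheorem}[Theorem \ref{thm:period}]\label{main:period}
Let $(M,\theta)$ be a Rankin--Selberg space for which $X$ is orientable. There are a representation $V$ of $\check G$, depending only on $(M,\theta)$, and an orientation of $X$, such that
\[\Per_M(\cF)\cong\Wh(\cF)\otimes\bigoplus_{n\ge0}\Sym^n\big(\RG(\Sigma,V_\sigma)\big)[n]\]
for every $\theta$-regular perverse Hecke eigensheaf $\cF$ with eigenvalue $\sigma$. Moreover, $\Sym(V)$ is multiplicity-free.
\end{maintheorem}

If $V_\sigma$ has cohomology only in degree one, the right-hand side is $\Wh(\cF)\otimes\bigwedge^\bullet\rH^1(\Sigma,V_\sigma)$, placed in degree zero. We prove the formula naturally in $\cF$, for all $\theta$-regular perverse sheaves with nilpotent singular support. The proof uses neither a classification of Hamiltonian spaces nor the local conjecture of \cite{BZSV}.

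The representation $V$ is found as follows. Fixed points of a twist of the grading form a smooth toric variety in $M$, with a monoid $C$ of coweights. Hyperbolic localization expresses the period as a sum of Whittaker coefficients over $C$-valued divisors. This is an Euler product with local factor $\bigoplus_{\lambda\in C}V_\lambda$. Verdier duality then forces the local factor to be a symmetric algebra, and forces the corresponding complex on the symmetric powers of $\Sigma$ to be an intersection complex.

The last assertion of Theorem \ref{main:period} also limits the method. For example, no smooth affine space unfolds in this sense to the symmetric cube or the triple product $L$-function.

\subsection*{Relative Langlands duality}

Let $\mathbf N$ be a representation of $\check G$ on which some central cocharacter acts by a positive power of the scalars. Ginzburg \cite{Gin}, building on Teleman \cite{Tel}, describes the relative Langlands dual $M_{\mathbf N}$ of $\T^*\mathbf N$ by gluing two Whittaker spaces.

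\begin{maintheorem}[Theorem \ref{thm:dual}]\label{main:dual}
Suppose that $M_{\mathbf N}$ is a smooth symplectic variety and that $\Bun_G^{M_{\mathbf N}}$ is orientable. Then $M_{\mathbf N}$ is a Rankin--Selberg space, and Theorem \ref{main:period} holds for it with $V=\mathbf N$.
\end{maintheorem}

So for all these dual pairs, polarized or not, the period of a regular eigensheaf has the value predicted in \cite[\S12]{BZSV}, up to the normalization by a line. Example \ref{ex:cube} is a space with no polarization to which Theorem \ref{main:period} applies.

Earlier geometric results treat one family at a time. Lysenko computed Rankin--Selberg and linear periods \cite{Lys1,Lys2}, and our Proposition \ref{prop:IC} is modelled on the main local theorem of \cite{Lys1}. Feng and Wang \cite{FW} proved the conjecture for the Tate and Hecke periods. Chen and Wang \cite{CW} proved the Gross--Prasad case on the neutral component of the irreducible locus, using the Clifford action of \cite{LW}. Numerical Rankin--Selberg integrals are matched with dual pairs case by case in \cite{MWZ,Loh}.

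Our results stop short of the full conjecture in two respects. We do not compute the polar terms, so we do not identify the period sheaf over the whole stack of local systems. Also, Theorem \ref{main:period} says nothing about spaces without an open Whittaker space, such as those of Gross and Prasad.

\subsection*{Conventions}

Varieties and sheaf coefficients are over $\C$. The curve $\Sigma$ is connected of genus $g\ge2$, with canonical bundle $K$ and Jacobian $J$. The variety $M$ is connected, smooth and affine. We identify $\g^*$ with $\g$ and put $\fc=\g^*/\!/G$. Perverse sheaves are constructible. A \defterm{sign local system} is a rank one local system with monodromy in $\{\pm1\}$. For a coweight $\lambda$, we write $V_\lambda$ for the irreducible representation of $\check G$ with extremal weight $\lambda$.

\section{Background}

\subsection{Perverse pullbacks}

A point of $X=\Bun_G^M$ is a $G$-bundle $\cP$ together with a section $s$ of the $M$-bundle associated with $\cP$ and $K^{1/2}$. The twist is chosen so that $\mu\circ s$ is a Higgs field. We use the same notation for other groups and other graded varieties. If $S\subset M$ is locally closed and $G\times\Gm$-stable, then $X_S\subset X$ is the locally closed substack where the generic value of $s$ lies in $S$.

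By \cite[\S5.1]{KKPS2}, $\pi$ has a relative exact $(-1)$-shifted symplectic structure, and hence a relative d-critical structure in the sense of \cite{KKPS1}. Concretely, pull $X$ back to a scheme $\cB$ smooth over $\Bun_G$, and embed an open part of the result in a smooth $\cB$-scheme $h\colon U\to\cB$, with ideal $I$. The structure is then given by an element of $\cO_U/I^2$. If $f$ lifts this element and the relative derivatives of $f$ generate $I$, then $(U,f)$ is a \defterm{critical chart}. The structure is obtained by transgressing the exact symplectic form of $M$. It therefore has weight $2$ for the grading and is compatible with restriction to symplectic subvarieties.

Write $\varphi_f$ for the perverse exact functor of vanishing cycles and $\phi_f=\bigoplus_c\varphi_{f-c}$.

\begin{theorem}[{\cite{KKPS1}, \cite[\S\S2.1, 5.1]{KKPS2}}]\label{thm:KKPS}
Perverse pullbacks have the following properties.
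\begin{enumerate}
\item They commute with smooth base change. Twisting the orientation by a sign local system tensors $\pi^\varphi$ with it. The Verdier dual of $\pi^\varphi$ is the perverse pullback for $(M,\pm\omega)$ and a suitable orientation.
\item On a critical chart, $\pi^\varphi\cong Q\otimes\phi_fh^*[\dim h]$ for a sign local system $Q$. In particular, two charts for the same relative d-critical structure give the same functor on their overlap, up to a sign local system.
\item At a point $(\cP,s)$ of a critical chart, $df$ is the pullback of the Higgs field $\mu\circ s$, up to a fixed nonzero constant. If $\cF$ has nilpotent singular support, then $\pi^\varphi\cF$ is supported where $\mu\circ s$ is nilpotent.
\end{enumerate}
\end{theorem}

For a function $f$, let $\exp(f)$ be the constant sheaf on the closed set $\{\operatorname{Re}f\ge0\}$. As in \cite[\S3.2]{KKPS2}, vanishing cycles can be written as local cohomology:
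\begin{equation}\label{eq:vanishing}
\varphi_f\cG\cong\RG_{\{f=0\}}(\cG\otimes\exp(f)).
\end{equation}

\subsection{Whittaker coefficients}\label{sect:Whittaker}

Let $B=TN$ be a Borel subgroup, and let $\fb^-=\ft\oplus\fn^-$ be the opposite Borel subalgebra. A \defterm{Whittaker datum} is a $T$-bundle $\cT$ with a nonzero map $\alpha(\cT)\to K$ for each simple root $\alpha$. It defines a function $\psi$ on the stack $\Bun_N^\cT$ of $B$-bundles lifting $\cT$, namely the sum of the images in $\rH^1(\Sigma,K)$ of the extension classes. The corresponding coefficient is
\[W_\cT(\cF)=\RG_c(\Bun_N^\cT,\cF\otimes\exp(\psi))[\chi(\fb^-_\cT)].\]
Here $\chi$ is the Euler characteristic of a vector bundle on $\Sigma$, so that $\chi(\fb_\cT^-)=\dim\Bun_N^\cT-\dim\Bun_G$. The same formula defines a complex $W(\cF)$ on the base of any family of Whittaker data.

Fix a datum $\cT_0$ for which all the maps are isomorphisms, and put $\Wh=W_{\cT_0}$. Two choices differ by a bundle for the centre of $G$. For representations $V_1,\dots,V_k$ of $\check G$, let $E_{V_1,\dots,V_k}(\cF)$ be the complex on $\Sigma^k$ obtained by applying the Hecke functor and then $\Wh$. For an eigensheaf it equals $\Wh(\cF)\otimes(V_{1,\sigma}\boxtimes\dots\boxtimes V_{k,\sigma})$.

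\begin{theorem}\label{thm:Whittaker}
The following statements hold.
\begin{enumerate}
\item \textup{(Casselman--Shalika formula, \cite{FGV,Ras})} Let $\lambda_1,\dots,\lambda_k$ be antidominant. For the family $\cT_0(\sum\lambda_ax_a)$ over the complement of the diagonals in $\Sigma^k$, there is a natural isomorphism $W(\cF)\cong E_{V_{\lambda_1},\dots,V_{\lambda_k}}(\cF)$. It commutes with permutations of the points up to signs independent of $\cF$.
\item \textup{(\cite{NY,FR,NT})} If $\cF$ is perverse with nilpotent singular support, then $E_{V_{\lambda_1},\dots,V_{\lambda_k}}(\cF)$ is a local system in degree zero. Replacing $\cF$ by its Verdier dual dualizes this local system.
\item \textup{(\cite{AGKRRV,FR,GLC})} Hecke eigensheaves have nilpotent singular support. Every $\check G$-local system with Zariski dense monodromy has a cuspidal perverse eigensheaf $\cF$ with $\dim\Wh(\cF)=1$.
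\end{enumerate}
\end{theorem}

Of the two conventions for the direction of Hecke functors we take the one for which (1) holds as stated. Some of these references use the exponential $D$-module in place of $\exp$. This gives the same coefficients, since $\psi$ is homogeneous for a $\Gm$-action which is trivial on $\Bun_G$; see \cite[\S\S3.2, 5.5]{KKPS2}.

\subsection{Kempf--Ness strata}\label{sect:KN}

Let $\kappa=(\nu,w)$ be a cocharacter of $G\times\Gm$. Let $P$ be the attracting parabolic of $\nu$, with Levi $L$ and unipotent radical $N_P$. Let $M^0\subset M^+\subset M$ be the fixed and attracting loci of $\kappa$. They are closed, and there is a limit map $q\colon M^+\to M^0$. We obtain a correspondence
\[X\xleftarrow{\ p\ }X^+=\Bun_P^{M^+}\xrightarrow{\ q\ }X^0=\Bun_L^{M^0}\]
in which $q$ is of finite type. When $M$ is a point, $q_!p^*$ is the constant term $\CT_\nu$. Fix a Weyl invariant integral inner product on coweights. Then $\nu^*=(\nu,-)$ is a character of $L$, and $P$ is the stabilizer of a line of weight $\nu^*$ in a representation of $G$.

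Let $\theta$ be a character of $G$. A point of $M$ is semistable if some semi-invariant function of weight $\theta^k$, with $k>0$, is nonzero at it. We recall the Kempf--Ness stratification \cite{Kir,Hos}. There is a finite set $\Xi$ of primitive cocharacters $\nu$ with $\langle\theta,\nu\rangle<0$ such that, taking $\kappa=(\nu,0)$,
\[M\setminus M^\sst=\bigsqcup_{\nu\in\Xi}S_\nu,\qquad S_\nu\cong G\times^Pq^{-1}(O_\nu).\]
The strata are the successive differences of a filtration by closed subsets. The open set $O_\nu\subset M^0$ is the semistable locus for the rational character
\begin{equation}\label{eq:shifted}
\theta_\nu=\theta+\frac{|\langle\theta,\nu\rangle|}{(\nu,\nu)}\,\nu^*
\end{equation}
of $L$. The grading preserves all these sets. Since $\nu$ is central in $L$ and acts trivially on $M^0$, the Jacobian acts through $\nu$ on $\Bun_L$ and on $X^0$.

\begin{definition}\label{def:regular}
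A complex $\cF\in\Dbc(\Bun_G)$ is \defterm{$\nu$-regular} if the pullback of $\CT_\nu\cF$ along each orbit map $J\to\Bun_L$ has locally constant cohomology sheaves with no sign local system as a subquotient. It is \defterm{$\theta$-regular} if it is $\nu$-regular for all $\nu\in\Xi$.
\end{definition}

\begin{example}\label{ex:regular}
A cuspidal complex is $\nu$-regular for all noncentral $\nu$. A central $\nu$ occurs in $\Xi$ only if it has a fixed point on $M$. It is then a character of $\check G$, and an eigensheaf with eigenvalue $\sigma$ is $\nu$-regular if $\nu(\sigma)^{\otimes2}$ is nontrivial.

Suppose instead that $\cF$ has nilpotent singular support. Then so does $\CT_\nu\cF$ (see \cite[\S5.4]{KKPS2} and \cite[\S5]{FK}). Hence $\CT_\nu\cF$ is locally constant along $J$, and only countably many characters of $\pi_1(J)$ occur in it. Twisting $\cF$ by the pullback under $\theta$ of a character $\eta$ multiplies these by $\eta^{\langle\theta,\nu\rangle}$. So all but countably many such twists are $\theta$-regular.
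\end{example}

\section{Hyperbolic localization for perverse pullbacks}

In this section we fix $\kappa=(\nu,w)$ with $w\in\{0,1\}$ and compute the functor
\[\Phi_\kappa=q_!p^*\pi^\varphi\colon\Dbc(\Bun_G)\longrightarrow\Dbc(X^0).\]
We do so only Zariski locally and up to sign local systems, which is all that will be needed.

\subsection{Vanishing cycles}

Let $U$ be an affine variety with a $\Gm$-action. Let $U\xleftarrow{p^\pm}U^\pm\xrightarrow{q^\pm}U^0$ be its attracting and repelling correspondences, and put $\Hyp=q^+_!p^{+*}$.

\begin{lemma}\label{lem:Braden}
Let $\cG$ be an equivariant constructible complex on $U$, and let $f$ be a homogeneous function of weight $e\ge0$. There are natural isomorphisms
\[\Hyp(\phi_f\cG)\cong\phi_{f|U^0}(\Hyp\,\cG)\quad\text{if }e=0,\qquad\Hyp(\phi_f\cG)\cong\Hyp(\cG\otimes\exp(f))\quad\text{if }e>0.\]
\end{lemma}

\begin{proof}
We need Braden's isomorphism $q^-_*p^{-!}\cE\cong\Hyp\,\cE$ for complexes $\cE$ which are only $\R_{>0}$-equivariant, so we recall its proof. We may take $U$ to be a representation $U_0\oplus U_{>0}\oplus U_{<0}$. By the contraction principle \cite[\S3.1]{KKPS2}, $q^-_*p^{-!}\cE=\Hyp(p^-_*p^{-!}\cE)$. It remains to show that $\Hyp(j_*j^*\cE)=0$, where $j$ is the inclusion of $U\setminus U^-$.

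Pass to polar coordinates $(r,u)\mapsto r\cdot u$ on $U_{>0}$, with $r\in[0,\infty)$ and $u$ on the unit sphere. This is a proper modification. For $r>0$, the complex $\cE$ is pulled back along $(v_0,r,u,v_-)\mapsto(v_0,u,r^{-1}\cdot v_-)$. This map sends the parts with $r>0$ of product neighbourhoods of $(v_0,0,u,0)$ onto a basis of neighbourhoods of $(v_0,u,0)$, with intervals as fibres. So on $\{v_-=0\}$ the $*$-extension of $\cE$ is constant in $r\in[0,\infty)$. As $\RG_c([0,\infty),\C)=0$, the claim follows.

Now put $f^0=f|_{U^0}$. Since $e\ge0$, we have $f|_{U^-}=f^0\circ q^-$. Hence $q^-_*p^{-!}$ intertwines $\RG_{\{f=0\}}$ and $\RG_{\{f^0=0\}}$. Using \eqref{eq:vanishing} and Braden's isomorphism twice, we get
\[\Hyp(\varphi_f\cG)\cong\RG_{\{f^0=0\}}\Hyp(\cG\otimes\exp(f)).\]
If $e=0$, then $f|_{U^+}=f^0\circ q^+$, and we conclude by the projection formula, applied to each $f-c$. If $e>0$, then $f^0=0$. In that case also $\phi_f\cG=\varphi_f\cG$, because the finite set of critical values is stable under scaling.
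\end{proof}

\subsection{Equivariant charts}

We realize $q_!p^*$ as a hyperbolic localization, following \cite{DG}. Put $\cB=\Bun_G$, $\cB^+=\Bun_P$ and $\cB^0=\Bun_L$. Fix $x\in\Sigma$ and $n>0$. A tilde indicates that the bundle is trivialized over the divisor $nx$.

Over a given quasi-compact open subset of $\cB$, and for large $n$, the stack $\tilde\cB$ is a smooth separated scheme and $\tilde X$ is affine over it. Let $\Gm$ act on $\tilde X$ through $\nu$ on the trivialization and through $w$ on the section. A $\Gm$-equivariant bundle of type $\nu$ on $\Sigma$ is an $L$-bundle, and on $\Sigma\times\bA^1$ it is a $P$-bundle. It follows that the fixed and attracting loci are $\tilde X^0$ and $\tilde X^+$, and similarly for $\tilde\cB$. The map $\tilde X^+\to X^+\times_{X^0}\tilde X^0$ is a torsor for a unipotent group of dimension $n\dim N_P$. Therefore, after pullback to $\tilde X^0$ or to $\tilde\cB^0$,
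\begin{equation}\label{eq:level}
q_!p^*\cong\Hyp[2n\dim N_P].
\end{equation}

The next lemma is a relative form of a result of Joyce \cite[\S2.6]{Joy}.

\begin{lemma}\label{lem:chart}
Every $z\in\tilde X^0$ lies in an affine critical chart $(h\colon U\to\tilde\cB,f)$ with a compatible $\Gm$-action, such that $f$ has weight $2w$ and $U$ has the same relative tangent space at $z$ as $\tilde X$.
\end{lemma}

\begin{proof}
By Sumihiro's theorem we may assume that $\tilde\cB$ is affine. Embed $\tilde X$ equivariantly in the product of $\tilde\cB$ and a representation. Cut down by homogeneous equations of $\tilde X$ whose relative differentials at $z$ are independent, until the relative tangent spaces agree. After shrinking, this gives a smooth $h\colon U\to\tilde\cB$. We can always shrink to an invariant affine neighbourhood, since $z$ is a closed orbit. Let $I$ be the ideal of $\tilde X$, and let $f$ be a homogeneous lift of the d-critical structure.

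For any embedding, differentiating $f$ defines a map
\[\T_{\tilde X/\tilde\cB,z}\longrightarrow\ker\big(I\otimes\C_z\to\Omega_{U/\tilde\cB}\otimes\C_z\big).\]
The target is $\rH^{-1}$ of the fibre of the cotangent complex of the classical scheme $\tilde X$ over $\tilde\cB$, and the map does not depend on the embedding. It is surjective in a critical chart. For our $U$ the target is all of $I\otimes\C_z$. By Nakayama's lemma, the relative derivatives of $f$ generate $I$ near $z$.
\end{proof}

In such a chart, $U^+\to U^0\times_{\tilde\cB^0}\tilde\cB^+$ is, Zariski locally on $U^0$, a trivial bundle of affine spaces with positive weights. Any sign local system on the attracting locus is pulled back from the fixed locus, so it passes through $\Hyp$.

\subsection{Weight zero}

\begin{proposition}\label{prop:weightzero}
Let $\kappa=(\nu,0)$ with $\nu$ primitive, and let $\cF$ be $\nu$-regular. Then $\RG_c(Z,\Phi_\kappa\cF)=0$ for every $J$-stable open substack $Z\subset X^0$.
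\end{proposition}

\begin{proof}
Take a chart as in Lemma \ref{lem:chart}. Then $(U^0,f|_{U^0})$ is a critical chart for $\tilde X^0\to\tilde\cB^0$, with the structure defined by the Hamiltonian $L$-variety $M^0$. Moreover, $\Hyp(h^*\cF)$ is a shift of the pullback of $\CT_\nu\cF$. By Lemma \ref{lem:Braden} and \eqref{eq:level}, Zariski locally on $\tilde X^0$ we have
\begin{equation}\label{eq:CT}
\Phi_\kappa\cF\cong\phi_{f|U^0}(\CT_\nu\cF),
\end{equation}
up to a shift and a sign local system.

Put $\bar L=L/\nu(\Gm)$. The map $X^0\to\Bun_L$, together with its d-critical structure, is pulled back from $\bar X^0=\Bun_{\bar L}^{M^0}\to\Bun_{\bar L}$. The components of the fibres of $X^0\to\bar X^0$ are copies of $J\times\mathrm B\Gm$. So it suffices to show that $\Phi_\kappa\cF$ has no cohomology along any orbit $J\to X^0$.

Choose a smooth affine chart $\bar\cB$ of $\Bun_{\bar L}$ at the image of the orbit, over which the $\bar L$-bundle lifts to $L$. We get a smooth map $\bar\cB\times J\to\Bun_L$. A critical chart $(\bar U,\bar f)$ for $\bar X^0$ over $\bar\cB$ gives a critical chart $(\bar U\times J,\bar f)$ for $X^0$ which contains the whole orbit. Stratifying $\bar\cB$ and using regularity, we write the pullback of $\CT_\nu\cF$ to $\bar\cB\times J$ as a finite extension of complexes $\cE\boxtimes\eta$, where $\eta$ has rank one and $\eta^2\ne1$. So the restriction of $\phi_{\bar f}(\CT_\nu\cF)$ to the orbit is a finite extension of shifts of such $\eta$.

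Let $\tilde J\to J$ be the pullback of $\tilde X^0\to X^0$. By \eqref{eq:CT} and Theorem \ref{thm:KKPS}(2), this restriction agrees with $\Phi_\kappa\cF$ Zariski locally on $\tilde J$, up to a shift and a sign local system. The fundamental group of a dense open subset of $\tilde J$ surjects onto $\pi_1(J)$. Hence the cohomology sheaves of $\Phi_\kappa\cF|_J$ are local systems without trivial subquotients. Such local systems on $J$ are acyclic.
\end{proof}

\subsection{Weight two}

Now let $w=1$ and suppose that $\nu-2\check\rho$ is central. Then $P=B$ and $L=T$, and $\mu(M^0)$ lies in the sum of the negative simple root spaces. So the Higgs field of a point $(\cT,s)\in X^0$ is a collection of maps $\alpha(\cT)\to K$. Let $\T_j$ be the summand of weight $j$ in $\T_M|_{M^0}$.

\begin{proposition}\label{prop:weighttwo}
Let $Z\subset X^0$ be an open subscheme on which the Higgs fields are Whittaker data and $s^*\T_j=0$ for odd $j$. Then, Zariski locally on $Z$, there are a sign local system $Q$ and a natural isomorphism
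\[\Phi_\kappa\cF\cong Q\otimes W(\cF)[\ell],\qquad\ell=\chi(s^*\T_{\le0})-\chi(\fb^-_\cT).\]
\end{proposition}

\begin{proof}
The torsor $\tilde X^0\to X^0$ is Zariski locally trivial over $Z$. So we may work in a chart from Lemma \ref{lem:chart}, at a point $z$ over $(\cT,s)$. By Lemma \ref{lem:Braden}, we have to integrate $h^*\cF\otimes\exp(f)[\dim h]$ along $U^+\to U^0$.

The fibre coordinates of $U^+\to U^0$ have even positive weights, and $f$ has weight $2$. Thus
\[f|_{U^+}=\sum_ia_iy_i+\psi.\]
Here the $y_i$ are the coordinates of weight $2$ along the fibres of $U^+\to U^0\times_{\tilde\cB^0}\tilde\cB^+$, the $a_i$ are functions on $U^0$, and $\psi$ is a function of weight $2$ on $U^0\times_{\tilde\cB^0}\tilde\cB^+$. The other relative derivatives of $f$ have nonzero weight and vanish on $U^0$. So the $a_i$ cut out $\tilde X^0$ in $U^0$.

A closed half-space has no compactly supported cohomology. Integrating along the fibres of $U^+\to U^0\times_{\tilde\cB^0}\tilde\cB^+$ therefore gives the restriction of $\cF\otimes\exp(\psi)$ to $\tilde X^0\times_{\tilde\cB^0}\tilde\cB^+$, with a shift. The relative tangent space at $z$ is $\rH^0(\Sigma,s^*\T_M)$, so the shift is
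\[\sum_{j\le0}h^0(s^*\T_j)-\sum_{j\ge2}h^0(s^*\T_j)=\chi(s^*\T_{\le0}).\]
The equality follows from Serre duality and the perfect pairing $s^*\T_j\otimes s^*\T_{2-j}\to K$.

Finally, a function of weight $2$ on a fibre of $\tilde\cB^+\to\tilde\cB^0$ is determined by its differential at the fixed point. Over a point of $\tilde X^0$, the differential of $\psi$ is the Higgs field, by Theorem \ref{thm:KKPS}(3). Hence $\psi$ is the function of \S\ref{sect:Whittaker}, up to a constant which the $\Gm$-action absorbs. We conclude by \eqref{eq:level}.
\end{proof}

\section{Unfolding}

In this section we prove Theorem \ref{main:unfolding}.

\subsection{Generic reductions}

Let $\kappa$ be arbitrary. Let $S\subset M$ be locally closed and $G\times\Gm$-stable, and let $O\subset M^0$ be open and $L\times\Gm$-stable. Assume that
\begin{equation}\label{eq:stratum}
G\times^P(S\cap q^{-1}O)\longrightarrow S
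\end{equation}
is an isomorphism. Let $X^0_O\subset X^0$ be the open substack of sections which are generically in $O$, and put $X_S^+=q^{-1}(X_O^0)\cap p^{-1}(X_S)$. The \defterm{slope} of a point of $X^0$ or $X^+$ is the degree of the line bundle associated with $\nu^*$.

\begin{lemma}\label{lem:strata}
The map $X_S^+\to X_S$ is bijective on points, so the slope is a function on $X_S$. For every $b$, the locus of slope at most $b$ is open in $X_S$. The part of $X_S^+$ of slope $b$ is proper over the locus of slope $b$ in $X_S$.
\end{lemma}

\begin{proof}
By \eqref{eq:stratum}, a point $(\cP,s)$ of $X_S$ has a canonical $P$-reduction over $s^{-1}(S)$. It extends uniquely to $\Sigma$, and then $s$ takes values in $M^+$ because $M^+$ is closed. This proves the bijection. Reductions of a fixed slope form a separated scheme of finite type over $\Bun_G$. By noetherian induction, the slope is therefore a constructible function on $X_S$.

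Consider a family in $X_S$ over a discrete valuation ring $R$. The canonical reduction exists on an open subset of $\Sigma_R$ which meets the special fibre. It gives a saturated rank one subsheaf of the vector bundle associated with the representation of highest weight $\nu^*$. As $\Sigma_R$ is regular of dimension two, this subsheaf is a line bundle. Its degree is the slope of the generic point, and the degree of its saturation on the special fibre is the slope of the special point. So the slope cannot decrease under specialization, which proves openness. If the two slopes agree, the line bundle is a subbundle and the reduction extends over $\Sigma_R$. This is the valuative criterion for properness.
\end{proof}

\subsection{The unfolding theorem}

\begin{theorem}\label{thm:unfolding}
Let $\cF\in\Dbc(\Bun_G)$ be $\theta$-regular. Then $\RG_c(X_{M^\sst},\pi^\varphi\cF)\to\RG_c(X,\pi^\varphi\cF)$ is an isomorphism.
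\end{theorem}

\begin{proof}
We must show that $\RG_c(X_{S_\nu},\pi^\varphi\cF)=0$ for each $\nu\in\Xi$. We may fix the degree of the line bundle $\theta(\cP)$. Apply Lemma \ref{lem:strata} with $\kappa=(\nu,0)$, $S=S_\nu$ and $O=O_\nu$. Here $X^+_S=q^{-1}(X^0_O)$. So the locus of slope $b$ contributes $\RG_c(Z_b,\Phi_\kappa\cF)$, where $Z_b$ is the part of $X^0_O$ of slope $b$ and of the given degree. This vanishes by Proposition \ref{prop:weightzero}.

It remains to pass from the individual slopes to their union. The set $O_\nu$ is covered by the nonvanishing loci of finitely many homogeneous semi-invariants whose weights are positive multiples of $\theta_\nu$. At each point of $X^0_O$, one of them gives a nonzero section of a positive power of the line bundle associated with $\theta_\nu$, twisted by a fixed power of $K^{1/2}$. So the degree associated with $\theta_\nu$ is bounded below. By \eqref{eq:shifted}, so is the slope.

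Each open locus of slope at most $b$ is thus a finite union of strata, and has no compactly supported cohomology. These loci exhaust $X_{S_\nu}$, and $\RG_c$ commutes with increasing unions of open substacks.
\end{proof}

The map in the theorem is a direct sum over the connected components of $X$, so it is an isomorphism on each of them.

\section{Periods of Rankin--Selberg spaces}

In this section we compute the cohomology of the space of quasimaps and deduce Theorems \ref{main:period} and \ref{main:dual}.

\subsection{Setup}

\begin{definition}
A \defterm{Rankin--Selberg space} is a pair $(M,\theta)$, where $\theta$ is a $G\times\Gm$-semi-invariant function on $M$, such that the points of $M^\circ=\{\theta\ne0\}$ with nilpotent moment form a single free $G$-orbit $Gm_0$.
\end{definition}

We also write $\theta$ for the character of $G$ given by $\theta(gm)=\theta(g)\theta(m)$. Let $D_i$, for $i\in I$, be the components of the reduced divisor $D=M\setminus M^\circ$.

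The moment map is a submersion at $m_0$. So the orbit of $\mu(m_0)$ is open in the nilpotent cone, that is, $\mu(m_0)$ is regular. The grading preserves $Gm_0$, so a unique cocharacter $\kappa=(\nu,1)$ fixes $m_0$. Then $\nu$ acts on $\mu(m_0)$ with weight $-2$. We may therefore choose $T\subset B$ so that $\nu-2\check\rho$ is central. The map $M\to\fc$ is also a submersion at $m_0$, and we get a $\kappa$-equivariant exact sequence
\begin{equation}\label{eq:tangent}
0\longrightarrow\g\longrightarrow\T_{m_0}M\longrightarrow\T_0\fc\longrightarrow0.
\end{equation}
All its weights are even, and those of $\T_0\fc$ are positive.

\begin{lemma}\label{lem:ss}
The semistable locus for the character $\theta$ is $M^\circ$.
\end{lemma}

\begin{proof}
The orbit $Gm_0$ is closed in $M^\circ$. By Luna's slice theorem and \eqref{eq:tangent}, the map $M^\circ/\!/G\to\fc$ is \'etale at the image of $m_0$. So the domain $\cO(M^\circ)^G$ embeds $\Gm$-equivariantly in the completion of $\cO(\fc)$ at $0$. Homogeneous elements of this completion are polynomials, so $\cO(M^\circ)^G=\cO(\fc)$. Hence every semi-invariant of weight $\theta^k$ is divisible by $\theta^k$.
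\end{proof}

\subsection{The toric variety}

By \eqref{eq:tangent}, the closure $A$ of $Tm_0$ is a connected component of $M^0$. It is thus a smooth affine toric variety for $T$. Put
\[C=\{\lambda\colon\Gm\to T\mid\lambda(t)m_0\text{ has a limit as }t\to0\}.\]
This is a free commutative monoid with primitive generators. Applying $\mu$, we see that its elements are antidominant. We define two additive functions on $C$.
\begin{itemize}
\item The \defterm{degree} $\deg\lambda\in\N^I$ records the intersection numbers of the arc $\lambda(t)m_0$ with the $D_i$. We write $|\lambda|$ for their sum.
\item The action gives a map $\fb^-\otimes\cO_A\to\T_{\le0}$, which is an isomorphism over $Tm_0$ by \eqref{eq:tangent}. We write $\ell(\lambda)$ for the order of vanishing of its determinant along the arc.
\end{itemize}
If $\lambda\ne0$, the limit point has nilpotent moment and a nontrivial stabilizer, so it lies in $D$. Hence $|\lambda|>0$, and
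\begin{equation}\label{eq:positive}
\langle\theta,\lambda\rangle=\sum_i\ord_{D_i}(\theta)\,(\deg\lambda)_i>0.
\end{equation}

We will prove that $\ell(\lambda)=|\lambda|$. The next lemma is the part of this which we obtain from geometry. The rest will come from Verdier duality. Write $e_i$ for the standard basis of $\N^I$.

\begin{lemma}\label{lem:length}
Let $\lambda$ be a generator of $C$. Then $\ell(\lambda)\ge1$. If $\ell(\lambda)=1$, then $\deg\lambda=e_i$ for some $i$, and the image of $D_i$ in $\fc$ is dense in the image of the hyperplane $\lambda^\perp\subset\ft^*$. Distinct generators with $\ell=1$ have distinct degrees.
\end{lemma}

\begin{proof}
Let $z=\lim\lambda(t)m_0$. The determinant of $\ft\otimes\cO_A\to\T_0=\T_A$ has a simple zero at $z$. So $\ell(\lambda)\ge1$, with equality exactly when $\fn^-\to\T_{<0,z}$ is an isomorphism. Assume that this is the case.

Then $H=\mu^{-1}(\fb^-)$ is smooth at $z$. Its tangent space is the symplectic orthogonal of $\T_{<0,z}$, namely $\fn^-\oplus\T_{0,z}\oplus\T_{2,z}$. The cocharacter $\lambda$ acts on $\T_{0,z}$ with weights $1,0,\dots,0$, and $\T_{2,z}$ is the dual representation. On $\T_{2,z}$, the differential of $H\to\ft^*$ is dual to $\ft\to\T_{0,z}$. Hence near $z$ the fixed locus $H^\lambda$ maps submersively to $\lambda^\perp$.

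By \eqref{eq:positive}, $\lambda$ is not proportional to a coroot, so a general point of $\lambda^\perp$ is regular. Move $z$ inside $H^\lambda$ to a point over such an element, and then act by the centralizer of $\lambda$ in $N^-$. We obtain a $\lambda$-fixed point $z'$ of the cross-section $M_T=\mu^{-1}(\ft^{\mathrm{reg}})$. Near $z'$ we have $H\cong N^-\times M_T$. So $\lambda$ acts on $\T_{z'}M_T$ with weights $1,-1,0,\dots,0$. Choose homogeneous local coordinates on $M_T$, and let $\beta$ be the one of weight $1$.

The weight of $\lambda$ on the fibre of $\cO(D_i)$ is locally constant on $M^\lambda$. So $D_i$ has at $z'$, as it does at $z$, a local equation of weight $(\deg\lambda)_i$. On $M_T$ this equation is divisible by $\beta^{(\deg\lambda)_i}$. But $G\times^TM_T\to M$ is \'etale, so $D\cap M_T$ is reduced. Therefore $|\lambda|=1$, say $\deg\lambda=e_i$.

The $G$-translates of $\{\beta=0\}$ sweep out an open subset of $D_i$. This hypersurface flows to the $\lambda$-fixed locus, so the invariant function $\langle\mu,\lambda\rangle$ vanishes on it. Hence it maps dominantly to $\lambda^\perp$, which proves the claim about the image of $D_i$. In particular, $D_i$ determines the primitive vector $\lambda$ up to sign and the Weyl group. Positivity \eqref{eq:positive} and antidominance then determine $\lambda$.
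\end{proof}

\subsection{The Euler product}

For $d\in\Z^I$, let $X_d\subset X$ be the open and closed substack where $s^*\cO(D_i)$ has degree $d_i$. The open substack $X_d^\circ=X_d\cap X_{M^\circ}$ is empty unless $d\in\N^I$. In that case the divisors $s^*D_i$ define a map
\[\delta\colon X_d^\circ\longrightarrow\Sigma^{(d)}=\prod_i\Sym^{d_i}\Sigma.\]
From now on $\cF$ is perverse with nilpotent singular support. Put $\cK_d(\cF)=\delta_!(\pi^\varphi\cF|_{X_d^\circ})$.

Take $S=Gm_0$ and $O=Tm_0$. Then $S\cap q^{-1}O=Bm_0$, so \eqref{eq:stratum} is an isomorphism. There is a unique $T$-bundle $\cT_0$ with a section lying everywhere in $O$. It is a Whittaker datum, and we use it to define $\Wh$. Since $A$ is smooth toric, $X_O^0$ is the scheme of $C$-valued divisors $\sum\lambda_ax_a$ on $\Sigma$, where the corresponding bundle is $\cT_0(\sum\lambda_ax_a)$. Its component $Z_\lambda$ with $\sum\lambda_a=\lambda$ is a product of symmetric powers of $\Sigma$. The dimension of $Z_\lambda$ is the number of generators in $\lambda$, counted with multiplicity. Taking degrees gives a finite map $\delta_\lambda\colon Z_\lambda\to\Sigma^{(\deg\lambda)}$.

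\begin{proposition}\label{prop:Euler}
The complexes $\cK_d(\cF)$ have the following properties.
\begin{enumerate}
\item $\cK_d(\cF)$ has a natural finite filtration whose graded pieces are $\delta_{\lambda*}(\Phi_\kappa\cF|_{Z_\lambda})$, for $\lambda\in C$ of degree $d$.
\item Zariski locally on $Z_\lambda$, we have $\Phi_\kappa\cF\cong Q\otimes W(\cF)[\ell(\lambda)]$, with a sign local system $Q$ independent of $\cF$. In particular, the piece indexed by $\lambda$ is a sheaf placed in degree $-\ell(\lambda)$.
\item The Verdier dual of $\cK_d(\cF)$ is $\cK_d(\mathbb D\cF)$, formed for $(M,\pm\omega)$ and a suitable orientation.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{thm:KKPS}(3), $\pi^\varphi\cF|_{X_d^\circ}$ is supported on the closed substack $Y_d=X_d\cap X_S$. The function $\theta$ is $\kappa$-invariant, so $p$ maps $q^{-1}(X_O^0)$ into $X_{M^\circ}$. Hence on $q^{-1}(X^0_O)$ the complex $p^*\pi^\varphi\cF$ is supported on $X_S^+$. The map $\delta$ is invariant under the grading, so $\delta p=\delta_\lambda q$ over $Z_\lambda$. Lemma \ref{lem:strata} now gives (1).

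On $Z_\lambda$, the map $\fb^-_\cT\to s^*\T_{\le0}$ is injective with cokernel of length $\ell(\lambda)$. So (2) follows from Proposition \ref{prop:weighttwo} and Theorem \ref{thm:Whittaker}(1),(2).

For (3), it suffices to show that $Y_d$ is proper over $\Sigma^{(d)}$. At a point $(\cP,s)$ of $Y_d$, the section $s$ identifies $\cP$ with the bundle induced from $\cT_0$ away from the divisors $s^*D_i$. This identifies the reduced stack $Y_d$ with a locus in the Beilinson--Drinfeld Grassmannian over $\Sigma^{(d)}$. The locus is defined by two conditions: the section $m_0$ extends to $\Sigma$, and the extension pulls the $D_i$ back to the given divisors. The first is closed because $M$ is affine, and the second is then closed too. By Lemma \ref{lem:strata}, $Y_d$ is a finite union of strata of finite type, so it is quasi-compact. The Grassmannian is ind-projective, so $Y_d$ is projective.
\end{proof}

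\subsection{The $L$-function}

Define
\[V_i=\bigoplus_{\deg\lambda=e_i}V_\lambda,\qquad V=\bigoplus_{i\in I}V_i.\]
Let $d\in\N^I$ and $n=\sum d_i$. Consider the local system $E(\cF)$ on $\Sigma^n$ in which $V_i$ is inserted $d_i$ times. Push it forward to $\Sigma^{(d)}$ and take invariants under $\prod S_{d_i}$. Call the resulting sheaf $\cL_d(\cF)$. Then $\cL_d(\cF)[n]$ is the intermediate extension of its generic local system.

\begin{proposition}\label{prop:IC}
We have $\ell(\lambda)=|\lambda|$ for all $\lambda\in C$, and each $V_i$ is irreducible or zero. For each $d$ there are a sign local system $Q_d$ on $\Sigma^{(d)}$ and a natural isomorphism
\[\cK_d(\cF)\cong Q_d\otimes\cL_d(\cF)[n].\]
Moreover, $\bigotimes_i\Sym^{d_i}V_i\cong\bigoplus_{\deg\lambda=d}V_\lambda$.
\end{proposition}

\begin{proof}
The case $d=0$ is immediate from Proposition \ref{prop:Euler}, so let $n\ge1$. Choose $\sigma$ with Zariski dense monodromy, which is possible as $g\ge2$, and an eigensheaf $\cF_\sigma$ as in Theorem \ref{thm:Whittaker}(3). Say that a local system on a dense open subset of $\Sigma^k$ has \emph{type} $(\lambda_1,\dots,\lambda_k)$ if it is the twist of $V_{\lambda_1,\sigma}\boxtimes\dots\boxtimes V_{\lambda_k,\sigma}$ by a sign local system. Since $\check G$ is connected, such a local system is irreducible and determines its type.

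Let $\iota\colon\Delta\to\Sigma^{(d)}$ be the small diagonal, which is a copy of $\Sigma$. Generically on $\Delta$, the piece of $\cK_d(\cF_\sigma)$ indexed by $\lambda$ has type $\lambda$. Pieces of distinct types cannot cancel. Applying Proposition \ref{prop:Euler} to $\cF_\sigma$ and to $\mathbb D\cF_\sigma$, and using Theorem \ref{thm:Whittaker}(2), we obtain the following.
\begin{itemize}
\item[$(*)$] Let $\deg\lambda=d$. Generically on $\Delta$, the type $\lambda$ occurs exactly once in the cohomology of $\iota^*\cK_d(\cF_\sigma)$, in degree $-\ell(\lambda)$. It occurs exactly once in that of $\iota^!\cK_d(\cF_\sigma)$, in degree $\ell(\lambda)-2$. No other types occur.
\end{itemize}

\emph{Step 1: degree one.} If $n=1$, then $\iota$ is an isomorphism and $(*)$ gives $\ell(\lambda)=1$. By Lemma \ref{lem:length}, there is at most one element $\lambda_i\in C$ of degree $e_i$. So $V_i$ is $V_{\lambda_i}$ or zero.

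\emph{Step 2: intersection complexes.} Let $\Omega\subset\Sigma^{(d)}$ be a dense open subset such that $\ell(\lambda)=n$ whenever $\delta_\lambda(Z_\lambda)$ meets $\Omega$. We claim that $\cK_d(\cF)\cong Q\otimes\cL_d(\cF)[n]$ over $\Omega$, naturally in $\cF$, for a sign local system $Q$ on $\Omega$.

By Proposition \ref{prop:Euler}, both $\cK_d(\cF)$ and its Verdier dual are concentrated in degree $-n$ over $\Omega$. As $\dim\Omega=n$, the strict support and cosupport conditions hold. So $\cK_d(\cF)|_\Omega$ is the intermediate extension of its generic local system.

The map $\delta_\lambda$ is dominant only for $\lambda=\sum d_i\lambda_i$, and it is then an isomorphism. If this element does not exist, because $V_i=0$ for some $i$ with $d_i>0$, then both sides of the claim vanish. Otherwise, Proposition \ref{prop:Euler}(2) and Theorem \ref{thm:Whittaker}(1) prove the claim over a smaller dense open set. It remains to show that $Q$ is unramified along each prime divisor of $\Omega$.

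We test this on $\cF_\sigma$. Generically along the divisor, $\cK_d(\cF_\sigma)[-n]$ is the sheaf of inertia invariants of $Q\otimes\cL_d(\cF_\sigma)$. It has the piece indexed by $\sum d_i\lambda_i$ as a subquotient, since all pieces lie in one degree. Suppose that $Q$ is ramified. If the divisor is not a diagonal in one of the factors $\Sym^{d_i}\Sigma$, the invariants vanish, while the piece does not. If it is such a diagonal, the invariants carry $\bigwedge^2V_i$ at the double point, while the piece carries $V_{2\lambda_i}$. This is impossible, because $2\lambda_i$ is not a weight of $\bigwedge^2V_i$. The claim follows.

\emph{Step 3: induction.} Let $n\ge2$, and assume that $\ell(\lambda)=|\lambda|$ whenever $|\lambda|<n$. By additivity, $\ell(\lambda)=n$ for every $\lambda$ of degree $d$ which is not a generator. For a generator we have $\delta_\lambda(Z_\lambda)=\Delta$. So Step 2 applies to the complement $j\colon\Omega\to\Sigma^{(d)}$ of $\Delta$.

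Put $\cK=\cK_d(\cF_\sigma)$. Generically on $\Delta$, the complex $j_{!*}j^*\cK$ is concentrated in degree $-n$. For $n=2$ this is automatic. For $n\ge3$ it holds because $Q$ extends across $\Delta$, which then has codimension at least two.

Let $\lambda$ be a generator of degree $d$. By Lemma \ref{lem:length}, $\ell(\lambda)\ge2$. By $(*)$, the type $\lambda$ occurs in $\iota^*\cK$ in degree $-\ell(\lambda)$, and does not occur in $\iota^!\cK$ in that degree. The triangle
\[\iota^!\cK\longrightarrow\iota^*\cK\longrightarrow\iota^*j_*j^*\cK\]
shows that it occurs in $\iota^*j_*j^*\cK$ in degree $-\ell(\lambda)\le-2$. Since $\dim\Delta=1$, this complex agrees generically with $\iota^*j_{!*}j^*\cK$ in degrees at most $-2$. Hence $\ell(\lambda)=n$.

Step 2 now applies with $\Omega=\Sigma^{(d)}$ and gives the asserted isomorphism. Restricting it to $\Delta$ and comparing types with $(*)$ gives the last statement.
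\end{proof}

\begin{theorem}\label{thm:period}
Let $(M,\theta)$ be a Rankin--Selberg space for which $X$ is orientable. Then $\Sym(V)\cong\bigoplus_{\lambda\in C}V_\lambda$. For a suitable orientation there is an isomorphism
\[\Per_M(\cF)\cong\bigoplus_{n\ge0}\RG\big(\Sigma^n,E_{V,\dots,V}(\cF)\big)^{S_n}[n],\]
natural in $\theta$-regular perverse sheaves $\cF$ with nilpotent singular support. If $\cF$ is an eigensheaf with eigenvalue $\sigma$, then the contribution of $X_d$ is
\[\Wh(\cF)\otimes\bigotimes_i\Sym^{d_i}\big(\RG(\Sigma,V_{i,\sigma})\big)[d_i]\]
for $d\in\N^I$, and is zero otherwise.
\end{theorem}

\begin{proof}
The first statement is part of Proposition \ref{prop:IC}. By Theorem \ref{thm:unfolding} and Lemma \ref{lem:ss}, the contribution of $X_d$ is $\RG(\Sigma^{(d)},\cK_d(\cF))$. The Abel--Jacobi map $\Sym^k\Sigma\to\Pic^k$ is an isomorphism on $\rH_1$ for $k\ge1$. So $Q_d$ is pulled back from a sign local system on $\prod\Pic^{d_i}$. The line bundles $s^*\cO(D_i)$ map the whole of $X_d$ to this product. Twist the orientation on $X_d$ by the pullback of that local system. This makes $Q_d$ trivial, and Proposition \ref{prop:IC} gives the result.
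\end{proof}

For an arbitrary orientation, the same formula holds on $X_d$ after twisting each $V_{i,\sigma}$ by a sign local system on $\Sigma$ which does not depend on $\cF$.

\subsection{Application: duals of representations}

Let $\mathbf N$ be a representation of $\check G$. Let $\theta$ be a character of $G$ such that $\langle\theta,\lambda\rangle=k>0$ for all weights $\lambda$ of $\mathbf N$. Viewing the weights as linear functions on $\ft^*$, and counting them with multiplicity, put $p_{\mathbf N}=\prod\lambda\in\cO(\fc)$.

The formula $\xi\mapsto\prod\lambda(\langle\xi,\lambda\rangle)\in T$ defines a section of the group scheme of regular centralizers over $\{p_{\mathbf N}\neq0\}$. It therefore defines a $G$-equivariant automorphism $\gamma$ of the part of $G\times\cS$ over this open set. Put
\[M_{\mathbf N}=\operatorname{Spec}\{f\in\cO(G\times\cS)\mid\gamma^*f\in\cO(G\times\cS)\},\]
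with the grading inherited from the Whittaker space. By \cite[Theorem 3.2.4]{Gin}, this is the relative Langlands dual of $\T^*\mathbf N$; see also \cite[\S2.1]{Dias}.

\begin{theorem}\label{thm:dual}
Suppose that $M=M_{\mathbf N}$ is a smooth symplectic variety and that $X$ is orientable. Then $M$ is a Rankin--Selberg space with $V\cong\mathbf N$.
\end{theorem}

\begin{proof}
Regard $\theta$ as a function on $G\times\cS$, and put $\theta'=p_{\mathbf N}^k/\theta$. Then $\gamma^*\theta=p_{\mathbf N}^k\theta$ and $\gamma^*\theta'=\theta^{-1}$, so both functions lie in $\cO(M)$. For $f\in\cO(G\times\cS)$, the function $\gamma^*f$ has poles only along $p_{\mathbf N}=0$. Hence $\theta^rf\in\cO(M)$ for large $r$, and $\{\theta\ne0\}=G\times\cS$. In the same way, $\gamma$ identifies $M'=\{\theta'\neq0\}$ with $G\times\cS$. So $(M,\theta)$ and $(M,\theta')$ are both Rankin--Selberg spaces. We compute one period by both unfoldings.

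Distinct weights of $\mathbf N$ are not proportional, since they have the same value on $\theta$. So for each Weyl orbit $o$ of weights, $p_o=\prod_{\lambda\in o}\lambda$ is irreducible in $\cO(\fc)$. The components of $D$ which meet $M'$ are the closures $D_o$ of the divisors $\{p_o=0\}\subset M'$.

Let $\sigma$ have Zariski dense monodromy. By Example \ref{ex:regular}, $\cF_\sigma$ is regular for both characters. Let $a$ and $a'$ be the degrees of the line bundles in which $\theta(s)$ and $\theta'(s)$ take values. These are locally constant functions on $X$, and $a+a'$ is constant. Consider the components of $X$ which contribute to $\Per_M(\cF_\sigma)$.
\begin{itemize}
\item By Theorem \ref{thm:period} for $\theta$, the function $a=\sum\ord_{D_i}(\theta)d_i$ is maximal among them only when $d_i=\dim\rH^1(\Sigma,V_{i,\sigma})=(2g-2)\dim V_i$ for all $i$.
\item By Theorem \ref{thm:period} for $\theta'$, they all have $a'\ge0$, and one of them contains a section with values in $M'$. For this section $a'=0$ and $d_o=(2g-2)|o|$, and $d_i=0$ if $D_i$ does not meet $M'$.
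\end{itemize}
Neither statement depends on the orientation. Therefore $\dim V_o=|o|$, and the other $V_i$ vanish.

Write $V_o=V_{\lambda_o}$. By Lemma \ref{lem:length} and \eqref{eq:positive}, the orbit $o$ contains $c\lambda_o$ for some integer $c\ge1$. Let $m$ be the multiplicity of this weight in $\mathbf N$. From $\theta\theta'=p_{\mathbf N}^k$ and \eqref{eq:positive} we get
\[km=\ord_{D_o}(\theta)=\langle\theta,\lambda_o\rangle=k/c.\]
So $c=m=1$. Since $\dim V_o=|o|$, the weights of $V_o$ are exactly the elements of $o$. Thus $V$ and $\mathbf N$ have the same character.
\end{proof}

\subsection{Examples}

\begin{example}
Let $G=\mathrm{GL}_n\times\mathrm{GL}_n$ and $M=\T^*(\mathrm{GL}_n\times\bA^n)$. A point is a tuple $(u,A,v,w)$, with moment $(-uAu^{-1},A+v\otimes w)$. Take $\theta=\det(v,Av,\dots,A^{n-1}v)$. If $v$ is cyclic for $A$, then $A$ and $A+v\otimes w$ have the same characteristic polynomial only for $w=0$. So $(M,\theta)$ is a Rankin--Selberg space. The generators of $C$ have degrees $1,\dots,n$. Theorem \ref{thm:period} recovers the Rankin--Selberg convolution, and its first statement becomes Cauchy's identity.
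\end{example}

\begin{example}\label{ex:cube}
Let $E_1,E_2,E_3$ be two-dimensional vector spaces, and put
\[G=\Big\{(g_1,g_2,g_3)\in\prod\mathrm{GL}(E_i)\ \Big|\ \prod\det g_i=1\Big\},\qquad M=(E_1\otimes E_2\otimes E_3)\oplus\T^*E_1\oplus\T^*E_2,\]
graded by scaling. The first summand is the space of cubes of \cite{Bha}. It is irreducible, symplectic and of multiplicity one. So there is no invariant Lagrangian subspace at the origin, and $M$ has no polarization.

The second Chern class of the first summand is $\sum(4c_2(E_i)-c_1(E_i)^2)$, which is even because $\sum c_1(E_i)=0$. The other two summands are cotangent bundles. So $X$ is orientable by \cite[\S\S5.4, 5.6]{KKPS2}.

A cube $y$ has moments $A_i\in\mathfrak{sl}(E_i)$, whose common determinant is a multiple of the hyperdeterminant of $y$. The moment map of $M$ is represented by $(A_1+v_1\otimes w_1,A_2+v_2\otimes w_2,A_3)$. Put $\theta_i=\det(v_i,A_iv_i)$ and $\theta=\theta_1\theta_2$. On $\{\theta\ne0\}$, the moment is nilpotent exactly when the hyperdeterminant vanishes and $w_1=w_2=0$. This locus is irreducible of dimension $11=\dim G$.

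Suppose that $(g_1,g_2,g_3)$ fixes one of its points. For $i=1,2$, the element $g_i$ commutes with $A_i$ and fixes a cyclic vector, so $g_i=1$. Since $A_1\neq0$, the map $y\colon E_1^*\otimes E_2^*\to E_3$ is surjective, so $g_3=1$ too. The locus is therefore a single free orbit, and $(M,\theta)$ is a Rankin--Selberg space.

In bases $u_i,u_i'$ of the $E_i$, the toric variety is the affine space
\[y=a_1\,u_1u_2'u_3'+a_2\,u_1'u_2u_3'+a_3\,u_1'u_2'u_3,\qquad v_i=b_iu_i,\qquad w_i=0.\]
On it $\theta_1=b_1^2a_2a_3$ and $\theta_2=b_2^2a_1a_3$, up to constants. So each of the two divisors $D_i=\{\theta_i=0\}$ has a generator of degree $e_i$. On $D_i$, the matrices $A_i+v_i\otimes w_i$ and $A_3$ share an eigenvalue. By Lemma \ref{lem:length}, $V_i$ is the representation $\mathrm{std}_i\otimes\mathrm{std}_3^*$ of $\check G=\mathrm{GL}_2^3/\Gm$. Hence the period of $M$ categorifies $L(\sigma_1\otimes\sigma_3^*)\,L(\sigma_2\otimes\sigma_3^*)$.
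\end{example}

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[Bha04]{Bha} M. Bhargava, \emph{Higher composition laws I}, Ann. of Math. 159 (2004).

\bibitem[Bra03]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[CW26]{CW} K. Chen and Z. Wang, \emph{Gross--Prasad conjecture in geometric Langlands}, arXiv:2610.36377.

\bibitem[CKM14]{CKM} I. Ciocan-Fontanine, B. Kim and D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).

\bibitem[Des22]{Des} P. Descombes, \emph{Hyperbolic localization of the Donaldson--Thomas sheaf}, preprint (2022).

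\bibitem[Dia26]{Dias} B. da Silveira Dias, \emph{Rankin--Selberg duality via gluing}, arXiv:2607.22965.

\bibitem[DG16]{DG} V. Drinfeld and D. Gaitsgory, \emph{Geometric constant term functor(s)}, Selecta Math. 22 (2016).

\bibitem[FK26]{FK} J. F{\ae}rgeman and M. Kj{\ae}rsgaard, \emph{Local constancy of the Betti automorphic category over the moduli of curves}, arXiv:2610.12384.

\bibitem[FR22]{FR} J. F{\ae}rgeman and S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[FW25]{FW} T. Feng and J. Wang, \emph{Geometric Langlands duality for periods}, Geom. Funct. Anal. 35 (2025).

\bibitem[FGV01]{FGV} E. Frenkel, D. Gaitsgory and K. Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. 153 (2001).

\bibitem[GLC]{GLC} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture I--V}, preprints (2024); part I is arXiv:2405.03599.

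\bibitem[Gin25]{Gin} V. Ginzburg, \emph{Pointwise purity, derived Satake, and symplectic duality}, preprint (2025).

\bibitem[HL14]{HL} D. Halpern-Leistner, \emph{On the structure of instability in moduli theory}, arXiv:1411.0627.

\bibitem[Hos14]{Hos} V. Hoskins, \emph{Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. 65 (2014).

\bibitem[Joy15]{Joy} D. Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. 101 (2015).

\bibitem[KKPS25a]{KKPS1} A. A. Khan, T. Kinjo, H. Park and P. Safronov, \emph{Perverse pullbacks}, arXiv:2510.16563.

\bibitem[KKPS25b]{KKPS2} A. A. Khan, T. Kinjo, H. Park and P. Safronov, \emph{Period sheaves via perverse pullbacks}, arXiv:2510.18610.

\bibitem[KPS24]{KPS} T. Kinjo, H. Park and P. Safronov, \emph{Cohomological Hall algebras for 3-Calabi--Yau categories}, arXiv:2406.12838.

\bibitem[Kir84]{Kir} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

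\bibitem[LW25]{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.

\bibitem[Loh26]{Loh} C. J. S. Loh, \emph{Period integrals of distinguished polarised strongly tempered hyperspherical varieties}, arXiv:2603.23895.

\bibitem[Lys99]{Lys1} S. Lysenko, \emph{Local geometrised Rankin--Selberg method for $\mathrm{GL}(n)$}, arXiv:math/9905033.

\bibitem[Lys19]{Lys2} S. Lysenko, \emph{Linear periods of automorphic sheaves for $\mathrm{GL}_{2n}$}, arXiv:1903.01268.

\bibitem[MWZ24]{MWZ} Z. Mao, C. Wan and L. Zhang, \emph{Strongly tempered hyperspherical Hamiltonian spaces}, arXiv:2405.17699.

\bibitem[MN14]{MN} K. McGerty and T. Nevins, \emph{Morse decomposition for $D$-module categories on stacks}, arXiv:1402.7365.

\bibitem[NT22]{NT} D. Nadler and J. Taylor, \emph{The Whittaker functional is a shifted microstalk}, preprint (2022).

\bibitem[NY19]{NY} D. Nadler and Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

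\bibitem[Ras21]{Ras} S. Raskin, \emph{Chiral principal series categories I: finite dimensional calculations}, Adv. Math. 388 (2021).

\bibitem[Ric19]{Ric} T. Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem[SV17]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Tel21]{Tel} C. Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. 23 (2021).

\end{thebibliography}

\end{document}
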